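\documentclass[12pt,a4paper]{article}
\usepackage{fullpage,amsfonts,amssymb,amsmath}
\date{}
\def\Hom{\mathop{\mathrm{Hom}}}
\begin{document}

\begin{center}
{\bf ON THE FINITE QUOTIENTS OF ONE-RELATOR AND\\ FREE-BY-CYCLIC GROUPS}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\noindent\textsc{Abstract.} Using relative relators with Pride's unique max-min property, we construct infinitely many residually finite one-relator groups which have the same finite quotients, although no two of them are isomorphic, or even commensurable (Theorem 1). On two generators we obtain arbitrarily large finite families of non-isomorphic examples (Theorem 2). We also obtain arbitrarily large families of non-isomorphic groups $F_r\rtimes\mathbb{Z}$ with the same finite quotients, beginning with a pair for which $r=6$ (Theorem 4). Thus neither residually finite one-relator groups nor free-by-cyclic groups are distinguished from one another by their profinite completions.\\

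\noindent\textit{2020 Mathematics Subject Classification.} Primary 20E18, 20F05; Secondary 20E08, 20E26.\\

\noindent\textit{Key words and phrases.} Profinite rigidity, one-relator group, free-by-cyclic group, relative presentation, unique max-min property, commensurability.

\begin{center}
{\bf 1 Introduction}
\end{center}

A one-relator group can be very poorly reflected in its finite quotients: Baumslag [1] found a non-cyclic one which has the same finite quotients as $\mathbb{Z}$. That group is of course not residually finite, and the real problem is the following.\\

{\bf Question 1} (cf.\ [15]) If two residually finite one-relator groups have the same finite quotients, must they be isomorphic?\\

Moldavanskii and Sibyakova [15] showed that the answer is yes when one of the groups is $\langle a,s;\ sas^{-1}=a^n\rangle$. Bridson and Piwek [3] obtained a positive answer for one-relator groups with non-trivial centre. For general background on one-relator groups see [11].

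There is a parallel problem for mapping tori of free group automorphisms. We write $F_r$ for the free group of finite rank $r$. The groups $F_r\rtimes\mathbb{Z}$ are all residually finite.\\

{\bf Question 2} (cf.\ [3], [4], [9]) If two groups $F_r\rtimes\mathbb{Z}$ and $F_{r'}\rtimes\mathbb{Z}$ have the same finite quotients, must they be isomorphic?\\

The answer is yes when $r=r'=2$, by Bridson, Reid and Wilton [4], and when one of the groups has non-trivial centre [3]. Hughes and Kudlinska [9] proved that a generic free-by-cyclic group shares its finite quotients with only finitely many others. As far as we know, both questions have remained open. We show that the answer to each is no.

Our starting point is a theorem of Pride [19]. Adjoin to a residually finite group $H$ some new letters and one relator, with coefficients in $H$. If the word in the new letters has the {\it unique max-min property} (see \S2), then the resulting group is again residually finite, {\it whatever the coefficients are}. So we may use coefficients which the finite quotients of $H$ cannot tell apart, and then ask whether the new group remembers them.

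We write $[x,y]=xyx^{-1}y^{-1}$. For $m\geq1$ let
$$
G_m=\langle x,y,u,p,q;\ S_m[x,y]S_m^{-1}=[x,y]^6\rangle,\qquad S_m=u[x,y]^mu^{-1}[p,q]. \eqno{(1)}
$$
Two groups are {\it commensurable} if they have isomorphic subgroups of finite index.\\

\noindent{\bf Theorem 1} {\it For the one-relator groups $G_1,G_2,G_4,G_8,\ldots$ we have}:

(i) {\it each of them is residually finite};

(ii) {\it their profinite completions are all isomorphic};

(iii) {\it no two of them are commensurable}.\\

These groups have five generators. Two are enough for a negative answer to Question 1.\\

\noindent{\bf Theorem 2} {\it For each odd prime $k$ there are $(k-1)/2$ pairwise non-isomorphic, residually finite, two-generator one-relator groups with isomorphic profinite completions.}\\

Together these give\\

\noindent{\bf Theorem 3} {\it For every $d\geq2$ there are arbitrarily large families of pairwise non-isomorphic, residually finite one-relator groups on $d$ generators with isomorphic profinite completions. For $d\geq5$ there are infinite families.}\\

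The deduction takes only a few lines. Form the free product of each group in Theorem 1 or Theorem 2 with a fixed free group of finite rank. This preserves residual finiteness ([12], p417) and the isomorphism of the completions. By the uniqueness of the Grushko decomposition, non-isomorphic groups remain non-isomorphic.

We now turn to Question 2. Let $n$ be an odd prime, and let $F_{n+1}$ have basis $x$, $y_i$ $(i\in\mathbb{Z}/n)$. For $1\leq k\leq(n-1)/2$ define an automorphism $\alpha_k$ of $F_{n+1}$ by
$$
\alpha_k:\quad y_i\mapsto y_{i+1},\qquad x\mapsto x^{-1}y_ky_0^{-1}y_2^{-1}. \eqno{(2)}
$$

\noindent{\bf Theorem 4} {\it The groups $F_{n+1}\rtimes_{\alpha_k}\mathbb{Z}$ $(1\leq k\leq(n-1)/2)$ are pairwise non-isomorphic and have isomorphic profinite completions.}\\

The first pair occurs for $n=5$.

Some of the ingredients are old. Replacing a generator by a power prime to the order of a finite quotient is the device behind Baumslag's metacyclic groups with the same finite images [2], and groups of that kind appear in the proof of Theorem 4. Hempel [7] used the device for Seifert fibred spaces, and Wilkes [21] rescaled different pieces of a graph manifold group by different units. Infinite families of finitely presented residually finite groups with the same finite quotients go back to Pickel's metabelian examples [18].

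\begin{center}
{\bf 2 Max-min relators}
\end{center}

Let $\langle\mathbf{x},H;R\rangle$ be a relative presentation, and let $W$ be the word obtained from $R$ by omitting the coefficients from $H$. Give the letters of $\mathbf{x}$ non-zero integer weights so that $W$ has total weight $0$, and follow the partial sums around the cyclic word $W$. Suppose the weights can be chosen so that the largest and the smallest partial sums are each attained just once, and each between two different letters. Then $W$ has the {\it unique max-min property}. Pride [19] shows that the group presented is then a retract of an infinite cyclic extension of a free product $F*H$, with $F$ free, and that it is residually finite exactly when $H$ is.

The word $xyx^{-1}y^{-1}$, with weights $1$ and $2$, has partial sums $1,3,2,0$, and so has the property. This is the case of Pride's theorem that we need. We write out his construction for it.\\

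\noindent{\bf Lemma 1} [19] {\it Let $H$ be a finitely generated residually finite group, and let $h\in H$. Then $E=\langle x,y,H;\ [x,y]=h\rangle$ is residually finite.}\\

{\bf Proof.} Let $N$ be the free product of $H$ with the free group on $g,y$. Let $\mu$ be the automorphism of $N$ which fixes $g$ and the elements of $H$, and sends $y$ to $g^{-1}hyg$. Form $\overline{E}=N\rtimes_\mu\langle f\rangle$, where $\langle f\rangle$ is infinite cyclic and $f\nu f^{-1}=\mu(\nu)$ for $\nu\in N$. In $\overline{E}$ we have $[gf,y]=h$. Hence there are homomorphisms
$$
E\rightarrow\overline{E}\quad(x\mapsto gf),\qquad\qquad\overline{E}\rightarrow E\quad(g\mapsto x,\ f\mapsto1),
$$
both fixing $y$ and the elements of $H$. Their composite is the identity of $E$, so $E$ embeds in $\overline{E}$. The group $N$ is finitely generated and residually finite ([12], p417). So $\overline{E}$ is residually finite, by Mal'cev's theorem on split extensions ([14], p29).\\

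\noindent{\bf Remark 1} It is essential for us that $\langle h\rangle$ need not be closed in the profinite topology of $H$. We will take $H=\langle a,s;\ sas^{-1}=a^6\rangle$ and $h=a$, so that the closure of $\langle h\rangle$ is $\mathbb{Z}[1/6]$. This is the source of the infinite family. The shape of the relator matters here: imposing $w^2=a$ instead of $[x,y]=a$ would give $\langle w,s;\ sw^2s^{-1}=w^{12}\rangle$, which is not residually finite [13].

\begin{center}
{\bf 3 Two constructions}
\end{center}

We will alter groups in two ways: by making an element a commutator, and by making it a square. The resulting groups will be compared by counting homomorphisms.\\

\noindent{\bf Lemma 2} {\it If $G,G'$ are finitely generated and $|\Hom(G,Q)|=|\Hom(G',Q)|$ for every finite group $Q$, then $G,G'$ have isomorphic profinite completions.}\\

{\bf Proof.} Sorting homomorphisms by their images and using induction on $|Q|$, we see that $G$ and $G'$ have equally many epimorphisms onto each $Q$. So they have the same finite quotients. For finitely generated groups this implies that the completions are isomorphic [5].\\

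The next fact is classical (compare [8]). For an element $g$ of a finite group $Q$, let $N(g)$ be the number of pairs $(x,y)\in Q^2$ with $[x,y]=g$.\\

\noindent{\bf Lemma 3} {\it If $m$ is prime to the order of $g$, then $N(g^m)=N(g)$.}\\

{\bf Proof.} By the formula of Frobenius ([10], Problem 3.10),
$$
N(g)=|Q|\sum_\chi\chi(g)/\chi(1),
$$
where $\chi$ runs over the irreducible characters of $Q$. Let $\zeta$ be a root of unity with the same order as $g$. The automorphism $\zeta\mapsto\zeta^m$ of $\mathbb{Q}(\zeta)$ takes each $\chi(g)$ to $\chi(g^m)$, and it fixes the integer $N(g)$.\\

For an element $z$ of infinite order in a group $H$, put
$$
H[\sqrt{z}\,]=\langle w,H;\ w^2=z\rangle.
$$
This is a free product amalgamating $\langle z\rangle$, and so it acts on a Bass--Serre tree [20]. An element is {\it elliptic} if it fixes a vertex. The edges at the vertex stabilised by $H$ have as stabilisers the $H$-conjugates of $\langle z\rangle$.\\

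\noindent{\bf Lemma 4} {\it Let $H$ be non-cyclic, and let $z,z'\in H$ have infinite order in the abelianisation of $H$. Let $\phi:H[\sqrt{z}\,]\rightarrow H[\sqrt{z'}\,]$ be an isomorphism such that each of $\phi$, $\phi^{-1}$ carries $H$ into a conjugate of $H$. Then some automorphism of $H$ takes $z$ to $z'$ or to $z'^{-1}$.}\\

{\bf Proof.} After composing with an inner automorphism we have $\phi(H)\leq H$. Then $H\leq\phi^{-1}(H)\leq gHg^{-1}$ for some $g$. Since $H$ is not cyclic, it fixes only one vertex of each tree. So $gHg^{-1}=H$, and $\phi(H)=H$.

Let $v$ be the vertex of the second tree which is stabilised by $H$. The element $\phi(z)$ lies in $H$ and commutes with $\phi(w)$, which does not lie in $H$. So $\phi(z)$ fixes the two distinct vertices $v$ and $\phi(w)v$, and hence fixes an edge at $v$. Thus $\phi(z)$ is conjugate in $H$ to some power $z'^i$. Likewise $\phi^{-1}(z')$ is conjugate in $H$ to some $z^j$. Then $z$ is conjugate to $z^{ij}$, and abelianising gives $ij=1$.

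\begin{center}
{\bf 4 Proof of Theorem 1}
\end{center}

Let $B=\langle a,s;\ sas^{-1}=a^6\rangle$. Then $B=A\rtimes\langle s\rangle$, where $A$ is the normal closure of $a$. We identify $A$ with $\mathbb{Z}[1/6]$ so that $a$ corresponds to $1$. Introducing the generators $a=[x,y]$ and $s=S_m$ into (1) gives the relative presentation
$$
G_m=\langle x,y,u,p,q,B;\ [x,y]=a,\ \ ua^mu^{-1}[p,q]=s\rangle. \eqno{(3)}
$$
Throughout this section $m$ and $m'$ are powers of $2$.\\

\textit{Proof of} (i). The linear group $B$ is residually finite. By Lemma 1, so is
$$
H=\langle x,y,B;\ [x,y]=a\rangle,
$$
and hence so is $H*\langle u\rangle$. Now apply Lemma 1 to $H*\langle u\rangle$, with the relation $[p,q]=ua^{-m}u^{-1}s$. The result is $G_m$.\\

\textit{Proof of} (ii). Let $Q$ be a finite group, and let $P$ be the set of pairs $(a,s)\in Q^2$ with $sas^{-1}=a^6$. For such a pair, $a$ and $a^6$ have the same order, so this order is odd. Raising to the $m$th power is injective on elements of odd order. Therefore $(a,s)\mapsto(a^m,s)$ is a permutation of $P$.

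Let $M(a,s)$ be the number of triples $(u,p,q)\in Q^3$ with $uau^{-1}[p,q]=s$. Using (3), then Lemma 3, and then this permutation, we obtain
$$
|\Hom(G_m,Q)|=\sum_{P}N(a)M(a^m,s)=\sum_{P}N(a^m)M(a^m,s)=\sum_{P}N(a)M(a,s).
$$
The last sum does not depend on $m$, so Lemma 2 applies.\\

\textit{Proof of} (iii). Put $b=ua^mu^{-1}$. By (3), $G_m$ is the fundamental group of a graph of groups with three vertices and three edges. One vertex group is $B$. The other two are the free groups on $x,y$ and on $b,p,q$. We regard these as the fundamental groups of orientable surfaces $\Sigma_1,\Sigma_2$ of genus one, where $\Sigma_1$ has the single boundary curve $[x,y]$, and $\Sigma_2$ has the two boundary curves $b$ and $b[p,q]$. The edges, with $u$ as stable letter, join the three boundary curves to $B$ as follows:
$$
[x,y]=a,\qquad u^{-1}bu=a^m,\qquad b[p,q]=s.
$$

Let $T$ be the Bass--Serre tree. Each edge of $T$ joins a {\it $B$-vertex} to a {\it surface vertex}. For a $B$-vertex $v$, let $A_v$ be the conjugate of $A$ which fixes $v$. The stabilisers of the edges at a surface vertex are the boundary subgroups of the surface group. They are maximal cyclic subgroups of that group, and those belonging to different edges intersect trivially. It follows that
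$$
\mbox{\it a non-trivial element fixes at most one $B$-vertex.} \eqno{(6)}
$$

Let $T'$ be the tree for $G_{m'}$. Suppose that $\phi:\Gamma\rightarrow\Gamma'$ is an isomorphism between subgroups of finite index in $G_m$ and $G_{m'}$. We write $\Gamma_v$, $\Gamma_e$ for stabilisers in $\Gamma$, and similarly for $\Gamma'$. We must show that $m=m'$.\\

\textit{Step 1. For each $B$-vertex $v$ of $T$ there is a $B$-vertex $v'$ of $T'$ such that $\phi(\Gamma_v)=\Gamma'_{v'}$ and $\phi(\Gamma\cap A_v)=\Gamma'\cap A_{v'}$.}

Choose $g\neq1$ in $\Gamma\cap A_v$. As $\Gamma$ has finite index, there is $h\in\Gamma_v$ with $hgh^{-1}=g^r$ for some $r>1$. So $\phi(g)$ has translation length $0$ on $T'$, and is elliptic. Suppose it fixes no $B$-vertex. Then it lies in the stabiliser of a surface vertex $w$, but in no boundary subgroup. The same is true of $\phi(g)^r$, so $w$ is the only vertex fixed by either element. Hence $\phi(h)$ fixes $w$. This is impossible, since a non-trivial element of a free group is not conjugate to a proper power of itself.

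Thus $\phi(g)$ fixes a $B$-vertex $v'$. For each $\gamma\in\Gamma_v$ the elements $g$ and $\gamma g\gamma^{-1}$ have a non-trivial power in common. By (6), $\phi(\gamma)$ fixes $v'$. So $\phi(\Gamma_v)\leq\Gamma'_{v'}$. The same argument for $\phi^{-1}$, together with (6), gives equality. Finally, $\Gamma\cap A_v$ consists of those $g\in\Gamma_v$ which are conjugate in $\Gamma_v$ to $g^r$ for some $r>1$. This description is preserved by $\phi$.\\

\textit{Step 2. For each surface vertex $w$ of $T$ there is a surface vertex $w'$ of $T'$ such that $\phi(\Gamma_w)=\Gamma'_{w'}$.}

We have $\Gamma_w=\pi_1\Sigma$, where $\Sigma$ is a finite cover of $\Sigma_1$ or $\Sigma_2$. Let this group act on $T'$ through $\phi$. By Step 1 and (6), each boundary subgroup fixes a unique $B$-vertex of $T'$. So there is an equivariant map from the universal cover of $\Sigma$ to $T'$ which sends each boundary line to a $B$-vertex. Make it transverse to the midpoints of the edges. The preimage of these midpoints projects to a finite set of disjoint simple closed curves in the interior of $\Sigma$.

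An element represented by one of these curves fixes an edge of $T'$, and hence a $B$-vertex of $T'$. By Step 1 it also fixes a $B$-vertex of $T$. So it is trivial or lies in a boundary subgroup. Therefore each curve bounds a disc or is parallel to a boundary component [6]. Remove the outermost such discs and collars. What remains is a connected subsurface which carries the whole of $\pi_1\Sigma$. Its preimage in the universal cover is connected and invariant, and maps into a single component of the complement of the midpoints. So $\phi(\Gamma_w)$ fixes a vertex $w'$.

Since $\Gamma_w$ is not soluble, $w'$ is a surface vertex. The same argument applies to $\phi^{-1}$, and $\Gamma_w$ fixes no vertex of $T$ other than $w$. Hence $\phi(\Gamma_w)=\Gamma'_{w'}$.\\

\textit{Step 3. Conclusion.}

By (6), a $B$-vertex $v$ and a surface vertex $w$ are adjacent exactly when $\Gamma_v\cap\Gamma_w\neq1$. So Steps 1 and 2 give an isomorphism $T\rightarrow T'$ which is equivariant with respect to $\phi$ and takes $B$-vertices to $B$-vertices. Call an edge $e$ with $B$-vertex $v$ {\it horizontal} if $\Gamma_e\leq A_v$. By Step 1 the isomorphism preserves this property. A surface vertex lies over $\Sigma_1$ exactly when all its edges are horizontal. So the isomorphism also preserves the two kinds of surface vertex.

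Fix a $B$-vertex $v$, and identify $A_v$ with $\mathbb{Z}[1/6]$ by conjugating it to $A$. A finite quotient of $\mathbb{Z}[1/6]$ is cyclic of order prime to $6$. So $\Gamma\cap A_v=d\,\mathbb{Z}[1/6]$ for some positive integer $d$ prime to $6$. In $G_m$, the horizontal edges at $v$ have stabilisers $6^i\mathbb{Z}$ if they lead to $\Sigma_1$, and $6^im\mathbb{Z}$ if they lead to $\Sigma_2$, where $i$ ranges over $\mathbb{Z}$. As $d$ is prime to $6m$, their stabilisers in $\Gamma$ are respectively
$$
6^id\,\mathbb{Z}\qquad\mbox{and}\qquad6^imd\,\mathbb{Z}.
$$
The same holds at $v'$, with $m'$ and some $d'$ in place of $m$ and $d$.

The isomorphism $\phi:\Gamma\cap A_v\rightarrow\Gamma'\cap A_{v'}$ between subgroups of $\mathbb{Q}$ is multiplication by a rational number $\rho$. Comparing the two kinds of edge, we find integers $i,j$ with
$$
|\rho|\,d=6^id',\qquad|\rho|\,md=6^jm'd'.
$$
Thus $m/m'=6^{j-i}$. Since $m$ and $m'$ are powers of $2$, we conclude that $m=m'$.

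\begin{center}
{\bf 5 Proof of Theorem 2}
\end{center}

Now let $B=\langle a,s;\ sas^{-1}=a^2\rangle=A\rtimes\langle s\rangle$, with $A=\{a^\xi:\xi\in\mathbb{Z}[1/2]\}$. Put $M=2^k-1$. For $1\leq j\leq(k-1)/2$ let
$$
z_j=a^{\varepsilon_0}s\,a^{\varepsilon_1}s\cdots a^{\varepsilon_{k-1}}s,\qquad\varepsilon_i=\lfloor(i+1)j/k\rfloor-\lfloor ij/k\rfloor\in\{0,1\}.
$$
This is the Christoffel word with $j$ factors $as$ and $k-j$ factors $s$. As $j$ is prime to $k$, it belongs to a basis of the free group on $a,s$ [17]. Rewriting in that basis and eliminating $z_j$, we see that
$$
D_j=B[\sqrt{z_j}\,]=\langle a,s,w;\ sas^{-1}=a^2,\ w^2=z_j\rangle
$$
is a two-generator one-relator group. (For $k=5$ the two words are $s^4as$ and $s^2as^2as$.)

In $B$ we have $z_j=a^{x_j}s^k$, where $x_j=\sum\varepsilon_i2^i$. Thus $0<x_j<M$, and exactly $j$ of the $k$ binary digits of $x_j$ are $1$. Moreover {\it $x_j$ is prime to $M$}. For if a prime $r$ divided both, then $z_j$ would be trivial in the non-abelian quotient $(\mathbb{Z}/r)\rtimes(\mathbb{Z}/k)$ of $B$. That quotient would then be generated by the other basis element.\\

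\textit{Residual finiteness.} Give $a,s,w$ the weights $0,2,k$, and let $L$ be the kernel of the resulting epimorphism $D_j\rightarrow\mathbb{Z}$. Since $z_j$ has non-zero weight, $L$ acts on the Bass--Serre tree with trivial edge stabilisers and finitely many orbits of edges. Its non-trivial vertex stabilisers are the conjugates of $A$. So $L$ is a free product of finitely many conjugates of $A$ and a finitely generated free group.

For odd $q$, let $L_q$ be the normal closure of $a^q$ in $D_j$. Then $L/L_q$ is obtained from $L$ by replacing each free factor $A$ by $A/qA\cong\mathbb{Z}/q$. It is finitely generated and residually finite, and so its infinite cyclic extension $D_j/L_q$ is residually finite. By the normal form for free products, the $L_q$ have trivial intersection. So $D_j$ is residually finite. (This reduction is modelled on the last step of the proof of Theorem 1 in [19].)\\

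\textit{Finite quotients.} Let $Q$ be finite, and let $q$ be the product of $M$ and the odd part of $|Q|$. Every homomorphism $B\rightarrow Q$ factors through $B_q=(\mathbb{Z}/q)\rtimes\langle s\rangle$. Choose $\lambda$ prime to $q$ with $\lambda\equiv x_j\bmod M$, and put $\beta=(x_j-\lambda)/M$. The automorphism
$$
a\mapsto a^\lambda,\qquad s\mapsto a^\beta s
$$
of $B_q$ takes $as^k$ to $a^{\lambda+\beta M}s^k=z_j$. It follows that $|\Hom(D_j,Q)|=|\Hom(B[\sqrt{as^k}\,],Q)|$ for every $j$. Now apply Lemma 2.\\

\textit{Non-isomorphism.} Let $\phi:D_j\rightarrow D_{j'}$ be an isomorphism. The element $\phi(a)$ is conjugate to its square, so it is elliptic and has weight $0$. Hence no non-trivial power of it fixes an edge, and all these powers fix one and the same vertex. Every $B$-conjugate of $a$ has a non-trivial power in common with $a$, so $\phi(B)$ fixes that vertex. As $B$ is not cyclic, $\phi(B)$ lies in a conjugate of $B$. The same holds for $\phi^{-1}$. By Lemma 4, some automorphism of $B$ takes $z_j$ to $z_{j'}^{\pm1}$.

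An automorphism of $B$ preserves $A=[B,B]$, and acts on it as multiplication by a unit $\pm2^i$. The image of $s$ must act on $A$ as multiplication by $2$, so it has the form $a^\xi s$. Therefore $z_j$ is sent to $z_{j'}$, and $x_{j'}=\pm2^ix_j+M\xi$. In particular
$$
x_{j'}\equiv\pm2^ix_j\pmod M.
$$
Modulo $M$, doubling rotates the $k$ binary digits, and negation complements them. So $j'=j$ or $j'=k-j$. The second case is excluded because $j,j'\leq(k-1)/2$.

\begin{center}
{\bf 6 Proof of Theorem 4}
\end{center}

Let $K=\langle z,t;\ [z,t^n]\rangle$. The element $c=t^n$ is central, and $K/\langle c\rangle\cong\mathbb{Z}*(\mathbb{Z}/n)$. For $1\leq k\leq(n-1)/2$ put
$$
v_k=t^kzt^{-k}z^{-2},\qquad E_k=K[\sqrt{v_k}\,]=\langle z,t,w;\ [z,t^n],\ w^2=v_k\rangle.
$$

\textit{Identification of $E_k$.} Give $t,w,z$ the weights $1,1,-2$. Introduce generators $x,y$ of weight $0$ by $w=xt$ and $z=yt^{-2}$, and put $x_i=t^ixt^{-i}$, $y_i=t^iyt^{-i}$. Then
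$$
w^2=x_0x_1t^2,\qquad v_k=y_ky_0^{-1}y_2^{-1}t^2.
$$
So the two relations become $y_n=y_0$ and $x_0x_1=y_ky_0^{-1}y_2^{-1}$. In the second, $x$ occurs just once at its highest level and just once at its lowest, so the relation can be solved in either direction. Comparing with (2), we have $E_k\cong F_{n+1}\rtimes_{\alpha_k}\langle t\rangle$.\\

\textit{Finite quotients.} Let $Q$ be finite. Choose $\lambda$ prime to $|Q|$ with $\lambda\equiv k\bmod n$. The map
$$
(z,t,w)\mapsto(z,t^\lambda,w)
$$
is a permutation of $Q^3$. An element $z$ commutes with $t^n$ if and only if it commutes with $t^{\lambda n}$, and in that case $t^\lambda zt^{-\lambda}=t^kzt^{-k}$. So the permutation carries the triples satisfying the relations of $E_k$ onto those satisfying the relations of $E_1$. Now apply Lemma 2.\\

\textit{Non-isomorphism.} We first show that in the Bass--Serre tree of $E_k$,
$$
\mbox{\it if $g$ is elliptic and $g^n\neq1$ fixes an edge, then $g$ fixes that edge.} \eqno{(7)}
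$$
The element $g^n$ fixes the whole geodesic from a fixed vertex of $g$ to the edge. Working along this geodesic, it is enough to check the following: if $g$ lies in one of the two factors and $1\neq g^n\in\langle v_k\rangle$, then $g\in\langle v_k\rangle$. For the factor $\langle w\rangle$ this holds because $n$ is odd. Suppose $g\in K$. The image of $v_k$ in $\mathbb{Z}*(\mathbb{Z}/n)$ is cyclically reduced of length $4$. It is not a proper power, since its exponent sum in $z$ is $-1$. So it generates the centraliser of each of its non-trivial powers, and $g=v_k^ic^l$ for some $i,l$. The exponent sum of $t$ in $g^n$ is then $n^2l$, while in $v_k$ it is $0$. So $l=0$, which proves (7).

Let $\phi:E_k\rightarrow E_{k'}$ be an isomorphism. If $\phi(c)$ were not elliptic, then $\phi(K)$ would preserve its axis. As edge stabilisers are cyclic, $K$ would be soluble, which it is not. So $\phi(c)$ is elliptic, and so are its $n$th roots $\phi(t)$ and $\phi(ztz^{-1})$. These two roots do not commute, so they cannot fix a common edge. By (7), $\phi(c)$ fixes no edge. It therefore fixes exactly one vertex, and $\phi(K)$ fixes this vertex too. Thus $\phi(K)$ lies in a conjugate of $K$. The same holds for $\phi^{-1}$.

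By Lemma 4, some automorphism of $K$ takes $v_k$ to $v_{k'}^{\pm1}$. Hence $C_k\cong C_{k'}$, where
$$
C_k=\langle z,t;\ [z,t^n],\ t^kzt^{-k}=z^2\rangle.
$$
Let $k^*$ be a positive integer with $kk^*\equiv1\bmod n$. In $C_k$ we have
$$
z=t^{kn}zt^{-kn}=z^{2^n},\qquad tzt^{-1}=t^{kk^*}zt^{-kk^*}=z^{2^{k^*}},
$$
and these two relations imply the defining ones. So $C_k=(\mathbb{Z}/(2^n-1))\rtimes\langle t\rangle$, with $t$ acting as multiplication by $2^{k^*}$. The finite normal factor is the set of torsion elements of $C_k$, and the two generators of the infinite cyclic quotient act on it as $2^{k^*}$ and $2^{-k^*}$. Since $2$ has order $n$ modulo $2^n-1$, the group $C_k$ determines $\pm k^*$ modulo $n$. Therefore $k\equiv\pm k'\bmod n$, and so $k=k'$.\\

\noindent{\bf Remark 5} Each of our examples contains a Baumslag--Solitar subgroup (for $E_k$, the free abelian group $\langle z,c\rangle$), and the groups $E_k$ have first Betti number $2$. We have not settled Question 2 for groups with first Betti number $1$. Nor have we settled either question for hyperbolic groups; hyperbolic one-relator groups have recently been announced to be virtually special, and so residually finite [16]. We also do not know whether infinite families as in Theorem 1 exist on fewer than five generators.

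\begin{center}
{\bf References}
\end{center}

\noindent [1] G.Baumslag, A non-cyclic one-relator group all of whose finite quotients are cyclic, {\it J. Austral. Math. Soc.} {\bf 10} (1969), 497-498.

\noindent [2] G.Baumslag, Residually finite groups with the same finite images, {\it Compositio Math.} {\bf 29} (1974), 249-252.

\noindent [3] M.R.Bridson and P.Piwek, Profinite rigidity for free-by-cyclic groups with centre, preprint (2024).

\noindent [4] M.R.Bridson, A.W.Reid and H.Wilton, Profinite rigidity and surface bundles over the circle, {\it Bull. London Math. Soc.} {\bf 49} (2017), 831-841.

\noindent [5] J.D.Dixon, E.W.Formanek, J.C.Poland and L.Ribes, Profinite completions and isomorphic finite quotients, {\it J. Pure Appl. Algebra} {\bf 23} (1982), 227-231.

\noindent [6] D.B.A.Epstein, Curves on 2-manifolds and isotopies, {\it Acta Math.} {\bf 115} (1966), 83-107.

\noindent [7] J.Hempel, Some 3-manifold groups with the same finite quotients, arXiv:1409.3509.

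\noindent [8] K.Honda, On commutators in finite groups, {\it Comment. Math. Univ. St. Paul.} {\bf 2} (1953), 9-12.

\noindent [9] S.Hughes and M.Kudlinska, On profinite rigidity amongst free-by-cyclic groups I: the generic case, {\it Proc. London Math. Soc.} {\bf 130} (2025).

\noindent [10] I.M.Isaacs, {\it Character Theory of Finite Groups}, Academic Press, New York, 1976.

\noindent [11] M.Linton and C.-F.Nyberg-Brodda, The theory of one-relator groups: history and recent progress, arXiv:2501.18306.

\noindent [12] W.Magnus, A.Karrass and D.Solitar, {\it Combinatorial Group Theory} (Second Edition), Dover, New York, 1976.

\noindent [13] S.Meskin, Nonresidually finite one-relator groups, {\it Trans. Amer. Math. Soc.} {\bf 164} (1972), 105-114.

\noindent [14] C.F.Miller III, {\it On group-theoretic decision problems and their classification}, Annals of Mathematics Studies {\bf 68}, Princeton University Press, 1971.

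\noindent [15] D.Moldavanskii and N.Sibyakova, On the finite images of some one-relator groups, {\it Proc. Amer. Math. Soc.} {\bf 123} (1995), 2017-2020.

\noindent [16] OpenAI, Virtual compact specialness of hyperbolic one-relator groups, preprint (2026).

\noindent [17] R.P.Osborne and H.Zieschang, Primitives in the free group on two generators, {\it Invent. Math.} {\bf 63} (1981), 17-24.

\noindent [18] P.F.Pickel, Metabelian groups with the same finite quotients, {\it Bull. Austral. Math. Soc.} {\bf 11} (1974), 115-120.

\noindent [19] S.J.Pride, On the residual finiteness and other properties of (relative) one-relator groups, {\it Proc. Amer. Math. Soc.} {\bf 136} (2008), 377-386.

\noindent [20] J.-P.Serre, {\it Trees}, Springer-Verlag, Berlin, 1980.

\noindent [21] G.Wilkes, Profinite rigidity of graph manifolds and JSJ decompositions of knot complements, {\it J. Algebra} {\bf 502} (2018), 538-587.

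\end{document}
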